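\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cgst}{\textsc{congest}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Distributed Complexity of Approximating\\ Maximum Independent Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to an $n^{o(1)}$ factor, the round complexity of every constant-factor approximation of maximum weight independent set in the \cgst{} model. For a constant $\gamma\in(0,1]$ and $k=\lfloor1/\gamma\rfloor$, the complexity of a $\gamma$-approximation is
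\[
n^{1+\frac{1}{2^k-1}\pm o(1)}.
\]
The algorithms are deterministic, and the lower bounds hold for randomized algorithms on graphs of diameter $3$. The best previous lower bounds were $\tilde\Omega(n^2)$ for $\gamma>3/4$ and $\tilde\Omega(n)$ for $\gamma>1/2$.

Unweighted graphs behave differently. For them we show that the complexity is $\tilde\Theta(n^2)$ for every constant $\gamma>1/2$, and $n^{1\pm o(1)}$ for every constant $\gamma<1/2$.
\end{abstract}

\section{Introduction}

In the \cgst{} model, the $n$ vertices of a network exchange $O(\log n)$-bit messages with their neighbors in synchronous rounds. Local computation is free, so NP-hardness is no obstacle. A maximum independent set (MaxIS) can be found in $O(n^2)$ rounds by collecting the graph, and with unbounded messages a $(1-\epsilon)$-approximation takes only polylogarithmic time~\cite{GKM}. How much does the bandwidth restriction cost when an approximation suffices?

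Censor-Hillel, Khoury and Paz~\cite{CKP} proved that an exact solution needs $\tilde\Omega(n^2)$ rounds. Bachrach, Censor-Hillel, Dory, Efron, Leitersdorf and Paz~\cite{BCDELP} used error-correcting codes to obtain lower bounds of $\Omega(n^2/\log^7n)$ for ratio $7/8+\epsilon$ and $\Omega(n/\log^6n)$ for ratio $5/6+\epsilon$. They also observed that two-party reductions cannot handle ratio $1/2$, and asked for the trade-off between ratio and time. The strongest bounds we know of are due to Efron, Grossman and Khoury~\cite{EGK}, who used many players. In weighted graphs they obtain $\Omega(n^2/\log^3n)$ for ratio $3/4+\epsilon$ and $\Omega(n/\log^3n)$ for ratio $1/2+\epsilon$, and the same holds without weights up to logarithmic factors.

The known fast algorithms achieve a ratio of order $1/\Delta$, where $\Delta$ is the maximum degree~\cite{KKSS}, or they treat restricted graph classes~\cite{CSu,FK}. To our knowledge, no polynomial lower bound was known for any ratio of at most $1/2$, and no $O(n^{2-\Omega(1)})$-round algorithm was known for any constant ratio. We give both, with matching exponents.

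\subsection{Our results, the obstacles, and the techniques}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\gamma\in(0,1]$ be a constant and let $k=\lfloor1/\gamma\rfloor$. The deterministic and the randomized round complexities of finding a $\gamma$-approximation of MaxIS in the \cgst{} model are:
\begin{enumerate}
\item $n^{1+1/(2^k-1)\pm o(1)}$ in weighted graphs;
\item $\tilde\Theta(n^2)$ in unweighted graphs if $\gamma>1/2$, and $n^{1\pm o(1)}$ in unweighted graphs if $\gamma<1/2$.
\end{enumerate}
\end{theorem}

Thus the weighted exponent takes the values $2,\frac43,\frac87,\frac{16}{15},\dots$, and drops at the ratios $\frac12,\frac13,\frac14,\dots$. Theorem~\ref{thm:main} is the combination of the four theorems summarized below.

\paragraph{Ratios above one half.}
We use many players, as in~\cite{EGK}, and a code gadget, as in~\cite{BCDELP}. We index the input by lines over a finite field. A player can use two of its vertices together only if its input contains the line through them. When the inputs are disjoint, the pigeonhole principle shows that few players can do this while also using the code gadget.
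\begin{itemize}
\item A $(1/2+\epsilon)$-approximation needs $\Omega(n^2/\log^2n)$ rounds with weights, and $\Omega(n^2/\log^4n)$ rounds without them (Theorem~\ref{thm:quad}).
\end{itemize}

\paragraph{All constant ratios.}
Adding players is not enough to go further. If a partition of the vertices cuts $c$ edges, the players can publish the graph induced by the endpoints of these edges using $\tilde O(c^2)$ bits. They can then solve MaxIS both on these vertices and on the remaining ones, and the better solution is a $1/2$-approximation. So for this ratio a single partition cannot prove more than $\tilde O(\min\{c^2,n^2\}/c)\le\tilde O(n)$ rounds.

We therefore embed $k$ communication problems in one graph, each with its own partition, and use a hybrid argument. The vertices that hold one problem lie on the cuts of the previous ones. These cuts must be sparse, and a sparse cut constrains only very large independent sets. Hence we need a graph that stores almost quadratically many bits, in which every independent set of a certain almost linear size certifies a stored bit. We build it from PCPs of proximity~\cite{BGHSV,DR,Dinur} and an inner-product labeling in the spirit of Behrend's construction and of dense Ruzsa--Szemer\'edi graphs~\cite{Behrend,AMS}.
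\begin{itemize}
\item A $(\frac1{k+1}+\epsilon)$-approximation needs $n^{1+1/(2^k-1)}/2^{O(\sqrt{\log n})}$ rounds with weights, and $n/2^{O(\sqrt{\log n})}$ rounds without them (Theorem~\ref{thm:all}).
\end{itemize}

\paragraph{Matching algorithms.}
Chang and Su~\cite{CSu} approximate MaxIS in minor-free graphs by collecting each cluster of an expander decomposition at a vertex of high degree. We show that in \emph{any} graph, $\tilde O(n/\eta)$ rounds suffice to collect clusters that have only $\eta n$ edges between them. We then recurse on the endpoints of these edges.
\begin{itemize}
\item A $1/k$-approximation takes $\tilde O(n^{1+1/(2^k-1)})$ rounds (Theorem~\ref{thm:algw}). Without weights, a $(1/2-\epsilon)$-approximation takes $\tilde O(n)$ rounds (Theorem~\ref{thm:algu}).
\end{itemize}

\subsection{Preliminaries}

We write $[m]=\{0,\dots,m-1\}$. Logarithms are binary, and $\tilde O,\tilde\Omega,\tilde\Theta$ hide factors of $\polylog n$. The network is connected, $n$ is known, and weights are positive integers bounded by a polynomial in $n$. Let $\OPT(G)$ be the maximum weight of an independent set. A $\gamma$-approximation is an independent set of weight at least $\gamma\cdot\OPT(G)$, and each vertex must output whether it belongs to the set. Randomized algorithms succeed with probability at least $2/3$. In the lower bounds, $n$ is sufficiently large and the hidden constants may depend on $k$ and $\epsilon$.

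We use the following codes. There are constants $R$, a power of two, and $\rho\in(0,1)$ such that for every $b$ there is a map $E:\{0,1\}^b\to\{0,1\}^{Rb}$ with three properties: it has a circuit of size $O(b)$, each message is a prefix of its codeword, and distinct codewords differ in at least a $\rho$ fraction of the coordinates. They are obtained from Spielman's codes~\cite{Spielman} by prepending the message and padding with zeros.

\subsection{Communication Complexity}

In \emph{promise disjointness}, each of $t$ players holds a subset of a universe of size $K$, and they communicate on a blackboard. In a \emph{no-instance} the sets are pairwise disjoint. In a \emph{yes-instance} one element lies in all sets, and the sets are otherwise disjoint. For constant $t\ge2$, distinguishing the cases with bounded error requires $\Omega(K)$ bits, even with public coins~\cite{BJKS,CKS}. We need a distributional version.

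\begin{claim}\label{clm:dist}
For constants $t\ge2$ and $\theta>0$ there is $\xi>0$ such that for every large $K$ there are distributions $\mu^1$ on yes-instances and $\mu^0$ on no-instances for which every public-coin protocol of at most $\xi K$ bits satisfies $\Pr_{\mu^1}[\text{accept}]-\Pr_{\mu^0}[\text{accept}]<\theta$.
\end{claim}

\begin{proof}
Consider the finite zero-sum game in which one side picks a deterministic protocol $\pi$ of at most $\xi K$ bits, the other picks a yes-instance $x$ and a no-instance $x'$, and the payoff is $\pi(x)-\pi(x')$. If the distributions do not exist, its value is at least $\theta$. By the minimax theorem, some public-coin protocol then accepts every yes-instance with probability at least $\theta$ higher than every no-instance. Repeating it $O(\theta^{-2})$ times and thresholding solves the problem with $O(\xi K/\theta^2)$ bits, which is impossible for small $\xi$.
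\end{proof}

\subsection{Families of Lower Bound Graphs with Several Partitions}

The next definition extends those of~\cite{CKP,EGK}, which use one partition.

\begin{definition}\label{def:family}
Fix constants $k,t$ and universes of sizes $K_0,\dots,K_{k-1}$. An input $x$ consists of a subset $x^{h,z}$ of the $h$-th universe for each $h\in[k]$ and $z\in[t]$. We call $(x^{h,z})_{z\in[t]}$ \emph{instance $h$}. Graphs $G_x$ on a common weighted set $V$ of $n$ vertices form a \emph{$\gamma$-gap family} with cuts $c_0,\dots,c_{k-1}\ge1$ if there are a number $W$ and, for each $h$, a partition $V=\bigcup_{z\in[t]}V^{h,z}$ such that:
\begin{enumerate}
\item Changing $x^{h,z}$ changes only edges with both endpoints in $V^{h,z}$.
\item In every $G_x$, the $h$-th partition cuts at most $c_h$ edges.
\item If all $k$ instances are yes-instances then $\OPT(G_x)\ge W$. If all are no-instances then $\OPT(G_x)<\gamma W$.
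\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:frame}
Given $\gamma$-gap families for which $\Lambda=\min_hK_h/(c_h\log n)$ tends to infinity with $n$, every randomized $\gamma$-approximation algorithm takes $\Omega(\Lambda)$ rounds on them.
\end{theorem}

\begin{proof}
Consider a $T$-round algorithm, and say that it accepts if the vertices it selects have total weight at least $\gamma W$. Take $\mu_h^1,\mu_h^0$ from Claim~\ref{clm:dist} with $K=K_h$ and $\theta=1/(3k)$. For $0\le i\le k$, let $a_i$ be the acceptance probability when the instances are independent, and instance $h$ is drawn from $\mu_h^1$ if $h<i$ and from $\mu_h^0$ otherwise. By property~3, $a_0\le1/3$ and $a_k\ge2/3$. So $a_{h+1}-a_h\ge\theta$ for some $h$.

Given instance $h$, the $t$ players draw the earlier instances from their yes-distributions and the later ones from their no-distributions, using public coins. By property~1, player $z$ knows all edges touching $V^{h,z}$, and everyone knows the edges cut by the $h$-th partition. Player $z$ simulates $V^{h,z}$, writes its messages on cut edges on the blackboard, and finally writes the weight selected in $V^{h,z}$. This protocol distinguishes $\mu_h^1$ from $\mu_h^0$ with advantage at least $\theta$, using $O((Tc_h+1)\log n)$ bits. By Claim~\ref{clm:dist}, this is more than $\xi K_h$.
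\end{proof}

\paragraph{Sites and hubs:}
In our constructions the vertices are divided among a constant number of \emph{sites}, and each $V^{h,z}$ is a union of sites. As a last step we always add to each site a \emph{hub}, adjacent to the whole site and to all other hubs. We also pad the graph to exactly $n$ vertices with a clique, which belongs to one site and is otherwise adjacent only to its hub. All these vertices have weight $1$. This makes the diameter at most $3$, adds $O(1)$ edges to each cut, and increases $\OPT$ by at most $2$.

\section{A Near-Quadratic Lower Bound above One Half}

In this section we prove the following.

\begin{theorem}\label{thm:quad}
For every constant $0<\epsilon\le1/2$, any randomized \cgst{} algorithm for a $(1/2+\epsilon)$-approximation of MaxIS requires $\Omega(n^2/\log^2n)$ rounds in weighted graphs and $\Omega(n^2/\log^4n)$ rounds in unweighted graphs, even if the diameter is at most $3$.
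\end{theorem}

\subsection{Amplifying a gap}

Both of our lower bounds use a variant of the derandomized graph product~\cite{AFWZ}. Fix constants $\eta,\delta\in(0,1)$ and let $r=\lceil2/(\eta\delta)\rceil$. For each $m$, fix permutations $\pi_1,\dots,\pi_r$ of $[m]$ such that the sets $\Gamma(a)=\{\pi_1(a),\dots,\pi_r(a)\}$ satisfy
\begin{equation}\label{eq:disp}
\Big|\bigcup_{a\in A}\Gamma(a)\Big|\ge(1-\delta)m\qquad\text{whenever }|A|\ge\eta m.
\end{equation}
Such permutations exist. For fixed sets with $|A|\ge\eta m$ and $|S|>\delta m$, the probability that $r$ random permutations all map $A$ outside $S$ is at most $(1-\delta)^{r\eta m}\le e^{-2m}$, and there are at most $4^m$ pairs $(A,S)$.

A \emph{block of length $m$} is a set of vertices partitioned into cliques indexed by $[m]$, called \emph{cells}. There may be edges between cells. Given a graph $B$ with some disjoint blocks, its \emph{amplification} $B^*$ is defined as follows. A block of length $m$ is replaced by the vertices $(a,\sigma)$, where $a\in[m]$ and $\sigma$ consists of one vertex from each cell of the block whose index is in $\Gamma(a)$. A vertex $v$ outside the blocks is kept, with $\sigma=\{v\}$. Two distinct vertices coming from the same block are adjacent if $\sigma\cup\sigma'$ is not independent in $B$. Any other two vertices are adjacent if $B$ has an edge between $\sigma$ and $\sigma'$. In particular, edges of $B$ inside a block affect only edges of $B^*$ inside that block.

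\begin{lemma}\label{lem:amp}
Suppose every block has length at least $2/\eta$. Below, $m$ is the length of the block in question.
\begin{enumerate}
\item If $B$ has an independent set that meets every cell, then $B^*$ has one with $m$ vertices in each block and the same vertices outside the blocks.
\item An independent set $I$ of $B^*$ has at most $m$ vertices in each block. Call a block \emph{heavy} if it contains at least $\eta m$ vertices of $I$. Then $B$ has an independent set $I'$ that contains the vertices of $I$ outside the blocks and meets at least $(1-\delta)m$ cells of each heavy block.
\item If two blocks of length $m$ have cells of size at most $Z$, and every edge of $B$ between them joins cells of equal index, then $B^*$ has at most $mr^2Z^{2r}$ edges between them.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let each $\sigma$ be the restriction of the given set to the cells of $\Gamma(a)$.

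For (2), vertices of a block with the same $a$ are adjacent, because cells are cliques. Let $I'$ be the union of the sets $\sigma$ over the vertices of $I$ that are in heavy blocks or outside the blocks. A heavy block has at least two vertices of $I$, so an edge inside $I'$, even inside a single $\sigma$, would give an edge inside $I$. Now apply~\eqref{eq:disp}.

For (3), an edge between $(a,\sigma)$ and $(a',\sigma')$ requires $\Gamma(a)\cap\Gamma(a')\ne\emptyset$. For each $a$ this holds for at most $r^2$ values of $a'$.
\end{proof}

\subsection{The lower bound}

Let $\ell=\lceil1/\epsilon\rceil$ and $t=\ell^3$, and let $q>\ell$ be a prime. Applying $E$ to padded binary representations gives a code $C:\mathbb F_q\to\{0,1\}^L$ of relative distance at least $\rho$, where $L=\Theta(\log q)$ is a multiple of $\ell$. We use a single instance of promise disjointness, whose universe is the set of $q^2$ affine functions from $\mathbb F_q$ to itself.

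\paragraph{The fixed graph construction:}
There is a site for each $p\in[t]$. It has \emph{row vertices} $a^p_{h,y}$ for $h\in[\ell]$ and $y\in\mathbb F_q$, and for each $h$ the row $\{a^p_{h,y}\}_y$ is a clique. It also has a block of length $L$, whose cell $s$ consists of the vertices $(p,s,b)$ for $b\in\{0,1\}^\ell$. We join $a^p_{h,y}$ to $(p,s,b)$ if $b_h\ne C(y)_s$. For $p\ne p'$, we join $(p,s,b)$ to $(p',s,b')$ if $b\ne b'$.

\paragraph{Constructing $G_x$ given the sets $x^0,\dots,x^{t-1}$:}
For $h\ne h'$, join $a^p_{h,y}$ to $a^p_{h',y'}$ unless $x^p$ contains the unique affine function $f$ with $f(h)=y$ and $f(h')=y'$. Amplify with $\eta=1/\ell$ and $\delta=\rho/4$. Give weight $L/\ell$ to row vertices and weight $1$ to all others, and add the hubs and the padding.

\begin{lemma}\label{lem:quad}
For a yes-instance, $\OPT(G_x)\ge2tL$. For a no-instance, $\OPT(G_x)<(1/2+\epsilon)\cdot2tL$.
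\end{lemma}

\begin{proof}
Suppose $f$ lies in every $x^p$. In each site, take the $\ell$ vertices $a^p_{h,f(h)}$, and from cell $s$ take the vertex with $b_h=C(f(h))_s$ for all $h$. This set is independent, so Lemma~\ref{lem:amp}(1) gives weight $2L$ per site.

Now let the sets be pairwise disjoint. Let $I$ be an independent set without hubs or padding, and let $I'$ be given by Lemma~\ref{lem:amp}(2). Call a site \emph{rich} if its block is heavy and $I$ meets at least two of its rows.

Suppose that $I$ meets the same two rows $h,h'$ in two rich sites $p\ne p'$. Let $a^p_{h,y}$ and $a^{p'}_{h,\tilde y}$ be its vertices in row $h$. For all but $2\delta L<\rho L$ indices $s$, the set $I'$ meets cell $s$ in both sites. Its two vertices there carry the same vector $b$, so $C(y)_s=b_h=C(\tilde y)_s$. Hence $y=\tilde y$, and the same holds in row $h'$. The affine function through the two common points then lies in $x^p\cap x^{p'}$, a contradiction.

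So at most $\binom\ell2<t/(2\ell)$ sites are rich. A rich site contributes at most $2L$, and any other site at most $L+L/\ell$. Thus $\OPT(G_x)\le tL(1+\frac3{2\ell})+2<tL(1+\frac2\ell)\le(1/2+\epsilon)\cdot2tL$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
By Lemma~\ref{lem:amp}(3), the partition into sites cuts $O(\log q)$ edges. By Lemma~\ref{lem:quad} we have a $(1/2+\epsilon)$-gap family, so Theorem~\ref{thm:frame} gives $\Omega(q^2/(\log q\log n))$ rounds. There are $O(q)$ vertices before padding, so we may take $q=\Theta(n)$.

To remove the weights, replace each row vertex by $L/\ell$ pairwise non-adjacent copies. This changes neither the optimum nor the cut, since row vertices touch no cut edge. Now take $q=\Theta(n/\log n)$.
\end{proof}

\section{Lower Bounds for All Constant Ratios}

We now go below the ratio $1/2$.

\begin{theorem}\label{thm:all}
Fix an integer $k\ge1$ and $0<\epsilon\le1/2$. Any randomized \cgst{} algorithm for a $(\frac1{k+1}+\epsilon)$-approximation of MaxIS requires $n^{1+1/(2^k-1)}/2^{O(\sqrt{\log n})}$ rounds in weighted graphs and $n/2^{O(\sqrt{\log n})}$ rounds in unweighted graphs, even if the diameter is at most $3$.
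\end{theorem}

We first build a gadget that replaces the row vertices, and then combine $k$ layers of such gadgets.

\subsection{The lookup gadget}

\begin{lemma}\label{lem:lookup}
There is a constant $0<\delta\le\rho/12$ such that for every sufficiently large power of two $m$ there are
\begin{itemize}
\item a universe $\mathcal U$ of size at least $m^2/2^{O(\sqrt{\log m})}$;
\item a code $C:\mathcal U\to\{0,1\}^L$ of relative distance at least $\rho$, where $L=\Theta(\log m)$ is a power of two;
\item for each $x\subseteq\mathcal U$, a graph $B_x$ that is a block of length $m$, with cells of size $2^{O(\sqrt{\log m})}$ and a \emph{tag} in $\{0,1\}$ on each vertex.
\end{itemize}
The vertices, cells and tags do not depend on $x$, and the following hold.
\begin{enumerate}
\item If $w\in x$, then $B_x$ has an independent set that contains, from every cell $s$, a vertex with tag $C(w)_{s\bmod L}$.
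\item If an independent set $I$ of $B_x$ meets at least $(1-\delta)m$ cells, then there is $w\in x$ such that for all but $\rho L/4$ values $e\in[L]$, the set $I$ contains a vertex with tag $C(w)_e$ in some cell $s\equiv e\pmod L$.
\end{enumerate}
\end{lemma}

We use PCPs of proximity, also called assignment testers, of quasi-linear size.

\begin{theorem}[Dinur~\cite{Dinur}, building on~\cite{BS}; see also~\cite{GM}]\label{thm:pcpp}
There are a constant $\beta\in(0,1]$ and a finite alphabet $\Sigma$ with the following property. For every satisfiable Boolean circuit $\Phi$ of size $S$ there is a list of at most $S\polylog S$ constraints, each on at most two variables, over the Boolean inputs of $\Phi$ and auxiliary variables in $\Sigma$, such that:
\begin{enumerate}
\item Every input accepted by $\Phi$ extends to an assignment that satisfies all constraints.
\item If an assignment violates at most a $\nu$ fraction of the constraints, then its input part is within relative Hamming distance $\nu/\beta$ of an input accepted by $\Phi$.
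\end{enumerate}
\end{theorem}

\paragraph{Intuition for the construction:}
View $x$ as a matrix. An independent set describes a row index $j$, a column index $l$, and a string $y$ with $y_l=1$ that is claimed to be row $j$. Fixed edges, which come from Theorem~\ref{thm:pcpp}, check that the description is well formed. The input edges check that $y$ is indeed row $j$. Each row has its own input edges, and labels ensure that those of the other rows do not interfere.

\paragraph{The labels:}
Let $d=\lceil\sqrt{\log m}\rceil$, $Q=2^{\lfloor(\log m)/d\rfloor-1}$ and $M=Q^d$, so that $m/4^d\le M\le m/2^d$. The elements of $P=[Q]^d$ are called \emph{positions}, and we also identify $P$ with $[M]$. For $u,j\in P$, let $u\oplus j$ be their coordinatewise sum modulo $Q$. Write $u\oplus j=u+j-Q\kappa$ with $\kappa\in\{0,1\}^d$, and define
\[
\lambda_j(u)=\big(\kappa,\ \ip\kappa j,\ \ip uj,\ \ip jj\big),
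\]
where the inner products are over the integers. A label has $O(d)$ bits.

\begin{claim}\label{clm:label}
If $\lambda_j$ and $\lambda_{j'}$ agree at both $u$ and $u\oplus j$, then $j=j'$.
\end{claim}

\begin{proof}
Let $z=j'-j$ and $v=u\oplus j$. Agreement at $u$ means that both labels have the same $\kappa$, that $\ip\kappa z=\ip uz=0$, and that $\|j\|=\|j'\|$. Agreement at $v$ gives $\ip vz=0$. Since $j=v-u+Q\kappa$, we get $\ip jz=0$. Hence $\|j'\|^2=\|j\|^2+\|z\|^2$, and $z=0$.
\end{proof}

\paragraph{The tables:}
Let $\mathcal U=(P\setminus\{0\})\times[M/R]$, which has the required size. Let $C$ apply $E$ to the binary representation of an element of $\mathcal U$, padded to the next power-of-two length. Then $L$ divides $M$, and $M$ divides $m$.

A \emph{symbol} is a string of a fixed length $O(d)$ with three fields: a label, a data bit and a tag bit. For $(j,l)\in\mathcal U$ and $y\in\{0,1\}^{M/R}$ with $y_l=1$, the \emph{valid table} $T_{j,l,y}$ assigns to position $u$ the symbol
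\[
T_{j,l,y}(u)=\big(\lambda_j(u),\ E(y)_u,\ C(j,l)_{u\bmod L}\big).
\]
The \emph{encoding} of a table $T$ consists of $M$ groups of bits, where group $u$ is $E(T(u))$.

There is a circuit $\Phi$ of size $M\polylog M$ that accepts exactly the encodings of valid tables. Indeed, messages are prefixes of their codewords, so $j,l,y$ appear at fixed places in the encoding. The circuit reads them, checks that $j\ne0$ and $y_l=1$, recomputes the encoding, and compares it with its input. Apply Theorem~\ref{thm:pcpp} to $\Phi$, and index the constraints by $[N]$. For large $m$ we have $N\le M\polylog M\le M2^d\le m$.

\paragraph{The fixed graph construction:}
We use the conflict graph of~\cite{FGLSS}. Cell $s\in[m]$ is responsible for position $u=s\bmod M$ and for constraint $s\bmod N$. A vertex of this cell is a partial assignment to the variables of group $u$ and of this constraint, which satisfies the constraint and sets group $u$ to $E(\vartheta)$ for some symbol $\vartheta$. We say that the vertex is \emph{at position $u$} and has symbol $\vartheta$. Its label, data bit and tag are those of $\vartheta$. Two vertices are adjacent if they give different values to some variable. Each cell is thus a clique of size $2^{O(d)}$.

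\paragraph{Constructing $B_x$ given $x\subseteq\mathcal U$:}
For $j\in P\setminus\{0\}$, let $x_j\in\{0,1\}^{M/R}$ be the indicator string of $\{l:(j,l)\in x\}$. For each such $j$ and each $u\in P$, add the following \emph{$(j,u)$-edges}. Join every vertex at position $u$ with label $\lambda_j(u)$ and data bit $1-E(x_j)_u$ to every vertex at position $u\oplus j$ with label $\lambda_j(u\oplus j)$.

\begin{proof}[Proof of Lemma~\ref{lem:lookup}]
For (1), let $w=(j,l)\in x$. The table $T_{j,l,x_j}$ is valid, so its encoding extends to an assignment satisfying all constraints. From each cell take the restriction of this assignment. These vertices have the required tags, and no fixed edge joins two of them. If a $(j',u)$-edge joined two of them, then $\lambda_{j'}$ and $\lambda_j$ would agree at $u$ and $u\oplus j'$, so $j'=j$ by Claim~\ref{clm:label}. But the chosen vertices at $u$ have data bit $E(x_j)_u$, so they touch no $(j,u)$-edge.

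For (2), set $\delta=\beta\rho^2/12$. The partial assignments in $I$ are consistent, so they extend to a full assignment. Each constraint belongs to at least $\lfloor m/N\rfloor\ge m/(2N)$ cells, so at most $2\delta N$ constraints are violated. The input part is therefore within relative distance $2\delta/\beta$ of the encoding of a valid table $T=T_{j,l,y}$.

Call a position $u$ \emph{good} if $I$ has a vertex at $u$ with symbol $T(u)$. At most $\delta M$ positions have no vertex of $I$. If $I$ has a vertex at $u$ with another symbol, then group $u$ differs from $E(T(u))$ in at least a $\rho$ fraction of its bits. So the fraction of positions that are not good is at most $\delta+2\delta/(\beta\rho)\le\rho/4$.

If $u$ and $u\oplus j$ are both good, then $E(y)_u=E(x_j)_u$, since otherwise $I$ would contain a $(j,u)$-edge. The map $u\mapsto u\oplus j$ is a bijection, so $E(y)$ and $E(x_j)$ differ in at most $\rho M/2$ coordinates. Hence $y=x_j$, and $y_l=1$ gives $w=(j,l)\in x$. Finally, at most $\rho L/4$ residue classes modulo $L$ contain no good position. A good position congruent to $e$ provides the required vertex with tag $C(w)_e$.
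\end{proof}

\subsection{The layered construction}

Let $t=\lceil2k/\epsilon\rceil$, and let $m=m_0\ge m_1\ge\dots\ge m_k$ be large powers of two, to be chosen later. For $h\in[k]$, apply Lemma~\ref{lem:lookup} with length $m_h$ to get $\mathcal U_h$, $C_h$, $L_h$ and graphs $B^h_x$. We require that every $L_h$ is at most $m_k$, so that it divides every $m_i$. Instance $h$ has universe $\mathcal U_h$.

\paragraph{Intuition for the construction:}
The sites form a $k$-dimensional grid, and each site has $k+1$ layers of equal value. To use layer $h<k$, a site must name an element of its set in instance $h$. To use any higher layer as well, it must agree on this element with the other sites on its grid line in direction $h$ that use both layers. For disjoint sets, almost every site is therefore confined to a single layer. Only the layers above $h$ have edges in direction $h$, which keeps the $h$-th cut small.

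\paragraph{Constructing $G_x$:}
There is a site for each $p=(p_0,\dots,p_{k-1})\in[t]^k$. It has a block $(p,i)$ of length $m_i$ for each \emph{layer} $0\le i\le k$.

For $i<k$, cell $s$ of block $(p,i)$ consists of the pairs $(v,b)$, where $v$ is a vertex in cell $s$ of $B^i_{x^{i,p_i}}$ and $b\in\{0,1\}^i$. For $i=k$, cell $s$ has one vertex for each $b\in\{0,1\}^k$. A vertex in cell $s$ of layer $i$ \emph{asserts} the value $b_h$ for the pair $(h,s\bmod L_h)$, for every $h<i$. If $i<k$, it also asserts the tag of $v$ for the pair $(i,s\bmod L_i)$. The edges are:
\begin{itemize}
\item \emph{Gadget edges.} Every cell is a clique. For $i<k$, vertices $(v,b)$ and $(v',b')$ of block $(p,i)$ are adjacent if $v$ and $v'$ are adjacent in $B^i_{x^{i,p_i}}$.
\item \emph{Site edges.} Two vertices of one site are adjacent if they assert different values for the same pair.
\item \emph{Grid edges.} Let $p,p'$ differ exactly in coordinate $h$, and let $i>h$. For each $s$, a vertex in cell $s$ of $(p,i)$ and a vertex in cell $s$ of $(p',i)$ are adjacent if their bits $b_h$ differ.
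\end{itemize}
Amplify this graph with $\eta=\epsilon/4$ and the constant $\delta$ of Lemma~\ref{lem:lookup}. Give weight $m/m_i$ to the vertices of layer $i$, and add the hubs and the padding. The result is $G_x$. Let $W=(k+1)t^km$.

\begin{lemma}\label{lem:layers}
If all instances are yes-instances, then $\OPT(G_x)\ge W$. If all are no-instances, then $\OPT(G_x)<(\frac1{k+1}+\epsilon)W$.
\end{lemma}

\begin{proof}
In the first case, let $w_h$ be the common element of instance $h$. In cell $s$ of block $(p,i)$, choose $b_h=C_h(w_h)_{s\bmod L_h}$ for all $h<i$. If $i<k$, choose $v$ from the set that Lemma~\ref{lem:lookup}(1) gives for $w_i$. Every assertion for a pair $(h,e)$ then has the value $C_h(w_h)_e$, so the chosen vertices are independent. By Lemma~\ref{lem:amp}(1), we obtain weight $m$ from each of the $(k+1)t^k$ blocks.

In the second case, let $I$ be an independent set without hubs or padding, and let $I'$ be given by Lemma~\ref{lem:amp}(2). Fix $h<i\le k$. Suppose that $p,p'$ differ exactly in coordinate $h$, and that the four blocks $(p,h),(p,i),(p',h),(p',i)$ are heavy.

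Apply Lemma~\ref{lem:lookup}(2) to the first components of the vertices of $I'$ in block $(p,h)$. We get $w\in x^{h,p_h}$ such that for all but $\rho L_h/4$ values of $e$, a vertex of $I'$ in site $p$ asserts $C_h(w)_e$ for $(h,e)$. In the same way we get $w'\in x^{h,p'_h}$ for site $p'$.

For all but $2\delta m_i$ indices $s$, the set $I'$ meets cell $s$ in both $(p,i)$ and $(p',i)$. Since $L_h$ divides $m_i$, all but $2\delta L_h$ values of $e$ have such an index $s\equiv e\pmod{L_h}$. If $e$ avoids all three exceptional sets, consider the two vertices of $I'$ in these cells. By the site edges, their bits $b_h$ are $C_h(w)_e$ and $C_h(w')_e$. By the grid edges, these bits are equal. Thus $C_h(w)$ and $C_h(w')$ have relative distance at most $\rho/2+2\delta<\rho$. So $w=w'$, contradicting disjointness.

It follows that for each pair $h<i$, at most $t^{k-1}$ sites have heavy blocks in both layers. A site with $z$ heavy blocks accounts for $\binom z2$ pairs, and $z\le1+\binom z2$. So there are at most $t^k+\binom{k+1}2t^{k-1}$ heavy blocks. Each contributes at most $m$, and every other block at most $\eta m$. Therefore
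\[
\OPT(G_x)\le\Big(\frac1{k+1}+\frac k{2t}+\eta\Big)W+2\le\Big(\frac1{k+1}+\frac\epsilon2\Big)W+2<\Big(\frac1{k+1}+\epsilon\Big)W.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Before padding, $G_x$ has at most $m2^{A\sqrt{\log m}}$ vertices, for a constant $A=A(k,\epsilon)$. Let $m$ be the largest power of two that is at most $n/2^{A\sqrt{\log n}}$.

Let $V^{h,z}$ be the union of the sites with $p_h=z$. The set $x^{h,z}$ affects only edges inside the blocks $(p,h)$ with $p_h=z$. Apart from edges between hubs, the $h$-th partition cuts only edges that come from grid edges in direction $h$, and these lie in layers above $h$. By Lemma~\ref{lem:amp}(3), we may take $c_h=m_{h+1}2^{O(\sqrt{\log n})}$. By Lemma~\ref{lem:layers} we have a gap family, and Theorem~\ref{thm:frame} gives the lower bound
\[
2^{-O(\sqrt{\log n})}\cdot\min_{h\in[k]}\frac{m_h^2}{m_{h+1}}.
\]

For the unweighted case take $m_0=\dots=m_k=m$. All weights are $1$, and the minimum is $m$.

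For the weighted case let $\tau=m^{1/(2^k-1)}$. For $i<k$, let $m_i$ be the least power of two that is at least $m\tau^{1-2^i}$, so $m_i\ge\sqrt m$. Let $m_k=\max_hL_h=\Theta(\log m)$. Since $m\tau^{1-2^k}=1$, we have $m_{h+1}=O(m\tau^{1-2^{h+1}}\log m)$ for every $h\in[k]$. Also $m_h^2\ge m^2\tau^{2-2^{h+1}}$. The minimum is therefore $\Omega(m\tau/\log m)$, as required.
\end{proof}

\section{Matching Upper Bounds}

We show that the exponents of the previous sections are optimal.

\begin{theorem}\label{thm:algw}
For every integer $1\le k\le\lceil\log\log n\rceil$, there is a deterministic \cgst{} algorithm that finds a $1/k$-approximation of weighted MaxIS in $\tilde O(n^{1+1/(2^k-1)})$ rounds. In particular, ratio $1/\lceil\log\log n\rceil$ takes $\tilde O(n)$ rounds.
\end{theorem}

\begin{theorem}\label{thm:algu}
For every constant $0<\epsilon<1/2$, there is a deterministic \cgst{} algorithm that finds a $(1/2-\epsilon)$-approximation of unweighted MaxIS in $\tilde O(n)$ rounds.
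\end{theorem}

\subsection{Collecting clusters}

The \emph{conductance} of a graph is the minimum, over its nontrivial cuts, of the number of cut edges divided by the smaller of the degree sums of the two sides. We use the following weak forms of known results.

\begin{theorem}\label{thm:exp}
In a graph with at most $s\le n$ vertices, the following can be done deterministically.
\begin{enumerate}
\item \emph{(\cite{CS}, Theorem~1.1 and the trade-off stated after it.)} In $\tilde O(s)$ rounds, remove at most half of the edges so that each remaining nontrivial component has conductance at least $1/\polylog n$.
\item \emph{(\cite{CHS}, Theorem~1.1.)} If the conductance is at least $1/\polylog n$, preprocess the graph in $\tilde O(s)$ rounds so that each later routing instance is solved in $\polylog n$ rounds. In a routing instance, each vertex $v$ is the source and the destination of at most $\deg(v)$ messages.
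\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:cluster}
Let $U\subseteq V$, and let $s\ge|U|$ and $n^{-3}\le\eta\le1$ be known. In $\tilde O(s/\eta)$ deterministic rounds, $U$ can be partitioned into clusters so that at most $\eta|U|$ edges join different clusters, and each cluster has a leader that knows the weighted subgraph induced by the cluster.
\end{lemma}

\begin{proof}
The components of $G[U]$ work in parallel, so assume that $G[U]$ is connected and has exactly $s\ge2$ vertices. Any $b$ messages can then be broadcast to all of $U$ in $O(s+b)$ rounds.

\emph{A summary of the graph.} Apply Theorem~\ref{thm:exp}(1) to $G[U]$, then to the removed edges, and so on. After $O(\log s)$ steps, the edges are partitioned into connected \emph{pieces} of conductance at least $1/\polylog n$, and each vertex lies in $O(\log s)$ pieces. Give each piece a name and preprocess it for routing. Define a multigraph $H$ on $U$ and one new vertex $z_K$ per piece $K$, by replacing each edge $\{u,v\}$ of $K$ with a path $u,z_K,v$. The multiplicity of $\{v,z_K\}$ is $\deg_K(v)$. So $H$ is described by $O(s\log s)$ messages, which we broadcast.

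\emph{The clusters.} Let $\phi=\eta/\log s$. All vertices perform the same local computation. Start with the single part $V(H)$, and split a part $Y$ into $S$ and $Y\setminus S$ whenever
\begin{equation}\label{eq:split}
|E_H(S,Y\setminus S)|<\phi\cdot\min\{|S\cap U|,\ |(Y\setminus S)\cap U|\}.
\end{equation}
At each split, charge $\phi$ to every vertex of $U$ on the side that has fewer of them. A vertex is charged at most $\log s$ times, so at most $\eta s$ edges of $H$ are cut. The clusters are the sets $Y\cap U$ for the final parts $Y$. If an edge of $G[U]$ joins two clusters, then its path in $H$ contains a cut edge. These paths are edge-disjoint, so at most $\eta s$ edges join different clusters.

\emph{The routes.} Each vertex broadcasts its weight and its degree inside its cluster. In each cluster, a vertex of maximum inner degree becomes the leader, and broadcasts its neighbors in the cluster. These are $O(s)$ messages in total.

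Consider a cluster $Y\cap U$ with $c$ vertices, whose leader has inner degree $\Delta$. Give supply $\Delta$ to each vertex of the cluster, and demand $c$ to each of the $\Delta$ inner neighbors of the leader. The net supplies sum to zero, and each has absolute value at most $s$. So the net supply of a set $S\subseteq Y$ has absolute value at most $s\cdot\min\{|S\cap U|,|(Y\setminus S)\cap U|\}$. Since~\eqref{eq:split} fails, this is at most $(s/\phi)|E_H(S,Y\setminus S)|$.

By the max-flow min-cut theorem, an integral flow in $H[Y]$ meets the demands with at most $f=\lceil s/\phi\rceil$ units per edge. Decompose it into simple paths, possibly of length zero. Each path consists of at most $s$ \emph{hops} of the form $u,z_K,v$. Every vertex writes its inner edges into $\Delta$ packets, one for each of its paths.

\emph{The schedule.} We use random delays as in~\cite{LMR}. Suppose each packet starts in an independent uniform phase in $[f]$, and then makes one hop per phase. The expected number of packets on a given edge of $H$ in a given phase is at most $1$. By a Chernoff bound and a union bound, for some choice of starting phases this number is always $O(\log n)$. The paths depend only on broadcast information, so all vertices can compute the same paths and the same such choice.

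In one phase, rank the packets that use each edge of $H$, and group the hops through a piece $K$ by the ranks on their two edges. This gives $O(\log^2n)$ groups, each of which is a routing instance in $K$. The pieces are edge-disjoint, so by Theorem~\ref{thm:exp}(2) a phase takes $\polylog n$ rounds. After $f+s=\tilde O(s/\eta)$ phases, each inner neighbor of a leader holds at most $s$ packets, and it forwards them to the leader directly.
\end{proof}

\begin{corollary}\label{cor:delete}
Let $U\subseteq V$, and let $s\ge|U|$ and $n^{-2}\le\eta\le1$ be known. In $\tilde O(s/\eta)$ deterministic rounds one can find a set $X\subseteq U$ with $|X|\le\eta|U|$, and a maximum weight independent set of $G[U\setminus X]$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:cluster} with $\eta/2$, and let $X$ be the set of endpoints of edges between clusters. Each leader solves the problem on its cluster minus $X$. Both $X$ and the solutions are broadcast within each component of $G[U]$ in $O(s)$ rounds.
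\end{proof}

\subsection{Weighted graphs}

\begin{proof}[Proof of Theorem~\ref{thm:algw}]
Let $\tau=n^{1/(2^k-1)}$ and $U_0=V$. For $i=0,\dots,k-1$, apply Corollary~\ref{cor:delete} to $U_i$ with $\eta_i=\tau^{-2^i}/2$, and let $U_{i+1}$ be the resulting set $X$. By induction, $|U_i|\le s_i:=2^{-i}n\tau^{1-2^i}$. Step $i$ therefore takes $\tilde O(s_i/\eta_i)=\tilde O(n\tau)$ rounds.

Since $s_k=2^{-k}<1$, the set $U_k$ is empty. So the $k$ sets $U_i\setminus U_{i+1}$ partition $V$, and we have an optimal solution in each of them. The weights of these solutions sum to at least $\OPT(G)$. We compute the weights over a spanning tree and output the heaviest solution.
\end{proof}

\subsection{Unweighted graphs}

Without weights, we need not delete all endpoints of edges between clusters. If the optimum is small, a solution blocks few vertices in other clusters. If it is large, we can afford a large additive error.

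\begin{proof}[Proof of Theorem~\ref{thm:algu}]
Apply Lemma~\ref{lem:cluster} to $V$ with $\eta=1$, and broadcast the set $F$ of at most $n$ edges between clusters. Run the following for each power of two $a\le n$, and output the largest independent set found.
\begin{enumerate}
\item Let $X$ be the set of vertices that touch more than $\sqrt{n/a}$ edges of $F$. Initially $|X|\le2\sqrt{na}$.
\item Go over the clusters in order. In cluster $Y$, choose a maximum independent set of $G[Y\setminus X]$, and add its $F$-neighbors to $X$. Let $I$ be the union of the chosen sets.
\item If $|X|\le s:=4\sqrt{na}$, apply Corollary~\ref{cor:delete} with $U=X$ and $\eta=\epsilon a/s$. This gives an independent set $J$ with $|J|\ge\OPT(G[X])-\epsilon a$.
\end{enumerate}
The set $I$ is independent, because the neighbors of a chosen vertex in later clusters are put in $X$. The set $X$ only grows, so its final value satisfies $|I|\ge\sum_Y\OPT(G[Y\setminus X])\ge\OPT(G[V\setminus X])$.

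Consider the value of $a$ with $a\le\OPT(G)<2a$. Each vertex of $I$ has at most $\sqrt{n/a}$ neighbors in $F$, so step~2 adds at most $2\sqrt{na}$ vertices to $X$. Hence step~3 is executed, and
\[
|I|+|J|\ge\OPT(G[V\setminus X])+\OPT(G[X])-\epsilon a\ge(1-\epsilon)\OPT(G).
\]
So the larger of $I$ and $J$ is a $(1/2-\epsilon)$-approximation.

Step~3 takes $\tilde O(s^2/(\epsilon a))=\tilde O(n)$ rounds. For step~2, order the clusters by the first visits to their leaders on an Euler tour of a spanning tree. The identifiers of the chosen vertices travel along the tour in a pipeline, followed by an end marker. When the marker first reaches a leader, the leader has seen all earlier choices. As it knows $F$, it knows the current $X$, and it inserts its own choices ahead of the marker. The marker crosses fewer than $2n$ edges and waits at most $n$ rounds in total. Broadcasting $I$ then tells everyone the final $X$. Thus step~2 takes $O(n)$ rounds.
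\end{proof}

\section{Discussion}

Theorem~\ref{thm:main} gives the exponent of the round complexity for every constant ratio, with one exception. For ratio exactly $1/2$ in unweighted graphs, our bounds are $n^{1-o(1)}$ and $\tilde O(n^{4/3})$.

Two further questions remain. The factor $2^{O(\sqrt{\log n})}$ in Theorem~\ref{thm:all} comes from the labels of the lookup gadget, and we do not know whether it can be made polylogarithmic. It is also open whether families with several partitions can pass the two-party barriers that~\cite{BCDELP} identified for other problems, such as ratio $2$ for minimum dominating set.

\end{document}
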